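\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Finite time loss of regularity for vortex sheets with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the interface between two incompressible, inviscid, irrotational fluids filling $\R^2$ or $\R^3$. For any positive densities and any positive surface tension, we construct a smooth drop whose boundary loses smoothness in finite time. There are no walls and no external forces. The main ingredient is a purely geometric continuation criterion: a solution exists as long as the curvature of the interface and finitely many of its derivatives stay bounded. The criterion assumes nothing about the velocities, or about the distance between different parts of the interface.
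\end{abstract}

\section{Introduction}

The interface between two ideal fluids is a vortex sheet, since the tangential velocity jumps across it. Without surface tension its motion is ill-posed in Sobolev spaces because of the Kelvin--Helmholtz instability, and analytic sheets can become singular (Moore \cite{Mo}, Duchon and Robert \cite{DR}, Caflisch and Orellana \cite{CO}). Surface tension removes this instability at high frequencies. Local well-posedness was then proved, in various geometries, by Ambrose \cite{Am}, Ambrose and Masmoudi \cite{AM}, Cheng, Coutand, and Shkoller \cite{CCS}, and Shatah and Zeng \cite{SZ}. Nevertheless, simulations by Hou, Lowengrub, and Shelley \cite{HLS}, and by Pugh and Shelley \cite{PS} for thin jet models, suggest that such sheets can still become singular, with the curvature diverging as a thin layer of fluid pinches.

An interface can break down by touching itself or by losing local regularity. When one fluid is replaced by vacuum, it can touch itself while staying smooth. These splash singularities were found by Castro, C\'ordoba, Fefferman, Gancedo, and G\'omez-Serrano \cite{CCFGG}, and in three dimensions by Coutand and Shkoller \cite{CS1}. For two fluids in the plane, Fefferman, Ionescu, and Lie \cite{FIL} and Coutand and Shkoller \cite{CS2} ruled out self-intersection as long as the interface and the velocity of one of the fluids remain smooth (see also \cite{GG} for contact with a bottom). Both papers raise the question whether the interface can lose local regularity; see \cite[Section 1 and Remark 1.2(iii)]{FIL} and \cite[Section 1.4]{CS2}.

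The closest result we know of is due to Coutand \cite{Cou}. He proved that a heavy drop falling under gravity in a symmetric planar container produces finite time blow-up of a norm which includes the $H^3$ norms of both velocities. That theorem leaves open the possibility that only the velocity blows up, while the interface stays smooth. Here we show that the interface itself can lose regularity. We do so in two and three dimensions, without walls or gravity, and for arbitrary densities.

We now describe the setting. Let $d\in\{2,3\}$ and $\rho^+,\rho^-,\sigma>0$. The interface $\Gamma_t\subseteq\R^d$ is a closed connected embedded hypersurface with interior $\Omega^+_t$ and exterior $\Omega^-_t$. We denote its outer unit normal by $n$, its normal velocity by $V$, and the sum of its principal curvatures by $H=\dv_\Gamma n$. The equations are
\begin{gather}
\rho^\pm(\partial_tu^\pm+u^\pm\cdot\nabla u^\pm)+\nabla P^\pm=0,\quad \dv u^\pm=0,\quad \curl u^\pm=0\qquad\text{in }\Omega_t^\pm,\label{euler}\\
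u^+\cdot n=u^-\cdot n=V,\qquad P^+-P^-=\sigma H\qquad\text{on }\Gamma_t.\label{bc}
\end{gather}
We write $u,P,\rho$ for the functions equal to $u^\pm,P^\pm,\rho^\pm$ on $\Omega^\pm_t$, and differentiate them separately in each fluid. By \eqref{bc}, $u$ is also divergence free as a distribution on $\R^d$. The energy
\begin{equation}\label{energy}
\frac12\int_{\R^d}\rho|u|^2+\sigma|\Gamma_t|
\end{equation}
is conserved, where $|\Gamma_t|$ is the length or area of $\Gamma_t$.

\begin{definition}
A {\it solution} on $[0,T)$ is a family $(\Gamma_t,u^\pm,P^\pm)$ satisfying \eqref{euler}--\eqref{bc} such that $\Gamma_t\in H^{11/2}$, $u^\pm\in H^{9/2}(\Omega^\pm_t)$, and $\nabla P^\pm\in H^3(\Omega_t^\pm)$ depend continuously on $t$.
\end{definition}

The condition on $P^\pm$ follows from the others by elliptic regularity. Sobolev embedding shows that $u^\pm$ is $C^2$ and $\partial_tu^\pm$ is $C^1$ in space up to $\Gamma_t$, which justifies the computations below.

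We use the following case of the local well-posedness theorem of Shatah and Zeng \cite{SZ}. If $\Gamma_0\in H^{11/2}$, and $u_0^\pm\in H^{9/2}(\Omega_0^\pm)$ are divergence and curl free with equal normal components on $\Gamma_0$, then there is a unique solution with these data on some time interval. Hence there is a unique maximal solution, and it inherits the symmetries of the data.

\begin{definition}
If $\Gamma$ is a closed hypersurface with second fundamental form $\mathrm{II}$ and $k\ge2$, we let
\[
\|\Gamma\|_{C^k}:=\sum_{j=0}^{k-2}\|\nabla_\Gamma^j\,\mathrm{II}\|_{L^\infty(\Gamma)},
\]
with the value $\infty$ if $\Gamma$ is not $C^k$.
\end{definition}

{\it Remark.} This quantity measures only local regularity. In particular, it stays bounded in a splash.

Our first main result answers the question above.

\begin{theorem}\label{T.blow}
Let $d\in\{2,3\}$ and $\rho^+,\rho^-,\sigma>0$. There are $C^\infty$ initial data, with $\Omega_0^+$ diffeomorphic to a ball, for which the maximal time of existence $T$ is finite and
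\begin{equation}\label{loss}
\limsup_{t\nearrow T}\|\Gamma_t\|_{C^9}=\infty.
\end{equation}
\end{theorem}

{\it Remarks.} 1. The drop is a dumbbell when $d=2$ and a biconcave disc when $d=3$. If its flat central part has thickness $2\delta$, then the initial kinetic energy is $O(\delta^{1/2})$ and $T=O(\delta^{1/4})$. Each norm $\|\Gamma_0\|_{C^k}$ is bounded uniformly in $\delta$.

2. The theorem in \cite{SZ} also holds in higher Sobolev spaces, so $\|\Gamma_t\|_{C^9}$ is bounded on an initial time interval.

3. We do not expect the order $9$ to be optimal. We do not prove that the curvature itself is unbounded, nor that the drop pinches at time $T$.

The proof that $T<\infty$ is short. Most of the work goes into our second main result, which identifies the singularity and needs no symmetry.

\begin{theorem}\label{T.crit}
Let $d\in\{2,3\}$ and $\rho^+,\rho^-,\sigma>0$. Every solution whose maximal time of existence $T$ is finite satisfies \eqref{loss}.
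\end{theorem}

{\it Remark.} In \cite{FIL,CS2} the interface has fewer derivatives, but the velocity of one fluid is assumed to stay smooth. In the one-fluid criterion of Hao, Luo, and Yang \cite{HLY}, self-intersection and blow-up of the normal velocity are separate alternatives. In Theorem \ref{T.crit} all such bounds, as well as the regularity of the interface in time, are consequences of its spatial regularity.

The proof of Theorem \ref{T.crit} needs estimates that hold uniformly when any number of pieces of $\Gamma_t$ are arbitrarily close to each other. We obtain them from the idea that Kiselev, Yao, and Zlato\v s \cite{KYZ} used for modified SQG patches touching the boundary of a half-plane. They control the interaction of a patch with its mirror image through the inequality $|\nabla h|\le C\sqrt h$ for a smooth non-negative gap $h$ (see \cite[Lemma 2.2]{KYZ}; the inequality goes back to Glaeser \cite{Gl}). In our problem it shows that in a fluid layer of thickness $h$, the velocity varies on the scale $\sqrt h$ rather than $h$. The source term $|\nabla u|^2$ of the pressure is then at most $Ch^{-1}$ times the square of a velocity norm, and its integral across the layer is bounded independently of $h$.

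Section \ref{S.layers} describes the geometry of the interface near time $T$ and proves the estimate in layers. In Section \ref{S.vel} we use it to bound the velocity. In Section \ref{S.crit} we show that no layer collapses and deduce Theorem \ref{T.crit}. Theorem \ref{T.blow} is proved in Section \ref{S.blow}.

\section{Estimates on regular interfaces and thin layers}\label{S.layers}

In Sections \ref{S.layers}--\ref{S.crit} we consider a solution on $[0,T)$ with
\begin{equation}\label{hyp}
T<\infty\qquad\text{and}\qquad\sup_{t<T}\|\Gamma_t\|_{C^9}<\infty,
\end{equation}
and show that it extends past $T$. After a shift of the initial time, this proves Theorem \ref{T.crit}. By \eqref{energy}, $\|u\|_{L^2}$ and $|\Gamma_t|$ are bounded. Constants $c,C>0$ may depend on the solution but not on $t$. We let
\[
N(t):=1+\sup_{s\le t}\big(\|u(s)\|_{L^\infty}+\|V(s)\|_{H^4(\Gamma_s)}\big),
\]
which is finite for $t<T$. Note that $H^4\subseteq C^2$ in dimensions up to three.

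\subsection{The interface near the final time}

\begin{lemma}\label{L.param}
There are $t_0<T$ and parametrizations $Z(\cdot,t):M\to\Gamma_t$ for $t\in[t_0,T)$, with $M:=\Gamma_{t_0}$, which are bounded in $C^8$ and converge in $C^7$ to an immersion $Z_T$ as $t\nearrow T$. They satisfy $\|\partial_tZ\|_{C^1}\le C\|V\|_{H^4}$.
\end{lemma}

\begin{proof}
The constants in this proof are independent of $t_0$. Let $n_0$ be the normal to $M$. The bounds on curvature and area give $s_0>0$ and a cover of $M$ by a bounded number of patches of fixed size, over each of which $(p,s)\mapsto p+sn_0(p)$, $|s|<2s_0$, is a coordinate system with uniform $C^8$ bounds. Other parts of the interface may pass through these coordinate neighborhoods.

For $t$ slightly larger than $t_0$, we parametrize $\Gamma_t$ by $Z(p,t)=p+\eta(p,t)n_0(p)$. By the implicit function theorem, this representation persists as long as $\|\eta\|_{C^1}<s_0$, and then \eqref{hyp} gives $\|\eta\|_{C^8}\le C$. Let $\psi$ be supported in one patch, and let $\chi\in C_c^\infty(-2s_0,2s_0)$ equal $1$ on $[-s_0,s_0]$. Since $\dv u=0$ on $\R^d$,
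\begin{equation}\label{flux}
\Big|\int_M\psi\,\partial_t\eta\,\mathcal J\Big|=\Big|\int_{\{s<\eta\}}u\cdot\nabla\big(\psi(p)\chi(s)\big)\Big|\le C\|\psi\|_{H^1},
\end{equation}
where $\mathcal J$ is the Jacobian of the coordinates at $s=\eta$. Thus $\|\partial_t\eta\|_{H^{-1}}\le C$. Interpolation gives $\|\eta(t)-\eta(t')\|_{C^7}\le C|t-t'|^\theta$ for some $\theta>0$. If $T-t_0$ is small, the representation therefore persists up to $T$, and $\eta$ converges in $C^7$. The last claim follows from $V\circ Z=\partial_t\eta\;n_0\cdot(n\circ Z)$.
\end{proof}

We write points of $\R^d$ as $(x,z)\in\R^{d-1}\times\R$ and split $u=(v,w)$ accordingly. The ball in $\R^{d-1}$ with center $0$ and radius $r$ is $B_r$.

\begin{lemma}\label{L.box}
Let $y\in Z_T(M)$ have $J$ preimages. There are orthonormal coordinates centered at $y$ and a cylinder $\C=B_r\times(-r,r)$ such that for all $t$ near $T$, the set $\Gamma_t\cap\C$ consists of the graphs of $J$ functions $f_1<\dots<f_J$ on $B_r$. They satisfy
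\[
|f_j|\le\frac r8,\qquad\|f_j\|_{C^9}\le C,\qquad\|\partial_tf_j\|_{H^4}\le C\|V\|_{H^4},\qquad\lim_{t\nearrow T}f_j(0,t)=0.
\]
\end{lemma}

\begin{proof}
Since $Z_T$ is an immersion of a compact manifold, $J$ is finite and $Z_T$ embeds a neighborhood of each preimage. These $J$ pieces have the same tangent plane at $y$. Indeed, a transversal intersection would persist for $t<T$, while $\Gamma_t$ is embedded. Take this plane to be $\{z=0\}$ and let $r$ be small. The claims follow from Lemma \ref{L.param}, \eqref{hyp}, and $\partial_tf_j=\pm V\sqrt{1+|\nabla f_j|^2}$.
\end{proof}

We call $\C$ a {\it box} and the graphs {\it sheets}. The regions between consecutive sheets are {\it layers}, and the two remaining parts of $\C$ are {\it outer regions}. Fix finitely many boxes such that the concentric cylinders $\frac14\C$ cover $Z_T(M)$; any given box may be included among them. Fix $t_1<T$ such that for $t\ge t_1$ these cylinders cover $\Gamma_t$ and Lemma \ref{L.box} applies in each box. We will increase $t_1$ when convenient.

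The outer regions have thickness at least $\frac78r$. Local estimates for the Neumann problem therefore give
\begin{equation}\label{outer}
\|u\|_{C^2}\le C(1+\|V\|_{H^4})\qquad\text{on the outer regions within }\tfrac12\C.
\end{equation}

In each layer or outer region we have $u=\nabla\phi$, and Bernoulli's law reads $\partial_t\phi+\frac12|u|^2+P/\rho=c(t)$. Let $z=f(x,t)$ be a sheet bounding that region, and regard traces on it as functions of $(x,t)$. With $\phi_f$ the trace of $\phi$, the traces satisfy
\begin{gather}
w=\partial_tf+v\cdot\nabla f,\qquad m:=\nabla\phi_f=v+w\nabla f,\label{kin}\\
\partial_t\phi_f+\B+\frac P\rho=c(t),\qquad\text{where}\quad\B:=\frac12|u|^2-w\,\partial_tf.\label{bern}
\end{gather}

\subsection{The velocity in a layer}

Consider a layer $\mathcal L$ between consecutive sheets $f<g$, and let $h:=g-f$. We first recall the inequality from \cite{Gl,KYZ} in the form that we need.

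\begin{lemma}\label{L.gl}
We have $|\nabla h|\le C\sqrt h$ on $B_{3r/4}$. Thus $\sqrt h$ is Lipschitz there, uniformly in $t$.
\end{lemma}

\begin{proof}
Let $K$ be a bound for $\|h\|_{C^2}$. Moving from $x$ in the direction $-\nabla h(x)$ gives $0\le h(x)-s|\nabla h(x)|+Ks^2$ for $0\le s\le r/4$. Take $s=\frac r4\sqrt{h(x)/K}$.
\end{proof}

The next lemma is similar to the gradient estimate of Bao, Li, and Yin \cite{BLY} in the narrow region between two insulators.

\begin{lemma}\label{L.layer}
If $(x,z)\in\overline{\mathcal L}$ and $x\in B_{r/2}$, then
\[
|\nabla u(x,z)|\le\frac{CN}{\sqrt{h(x)}}\qquad\text{and}\qquad|\nabla^2u(x,z)|\le\frac{CN}{h(x)}.
\]
\end{lemma}

\begin{proof}
Fix $x_0\in B_{r/2}$ and let $\epsilon:=\sqrt{h(x_0)}\le C$. Write $x=x_0+\epsilon\xi$ and $\bar h(\xi):=\epsilon^{-2}h(x)$. By Lemma \ref{L.gl}, on a ball $B_c$ of fixed radius we have $\frac12\le\bar h\le2$ and $\|\bar h\|_{C^9}\le C$. Let
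\[
\Psi(\xi,y):=\big(\epsilon^{-1}x,\ \epsilon^{-1}f(x)+y\bar h(\xi)\big)\qquad\text{for }(\xi,y)\in B_c\times(0,\epsilon).
\]
Then $\epsilon\Psi$ parametrizes the part of $\mathcal L$ over $x_0+\epsilon B_c$, and both $D\Psi$ and $(D\Psi)^{-1}$ are bounded in $C^8$.

The function $\varphi:=\epsilon^{-1}\phi(\epsilon\Psi)$ satisfies $|\nabla\varphi|\le CN$ and $\dv(\mathcal A\nabla\varphi)=0$, where $\mathcal A:=\bar h\,(D\Psi)^{-1}(D\Psi)^{-T}$ is uniformly elliptic. By \eqref{kin}, the last component of $\mathcal A\nabla\varphi$ equals $\partial_tf$ at $y=0$ and $\partial_tg$ at $y=\epsilon$. Hence
\begin{equation}\label{weak}
\int\mathcal A\nabla\varphi\cdot\nabla\zeta=\int\Big[\Big(\partial_tf+\frac y\epsilon\,\partial_th\Big)\partial_y\zeta+\frac{\partial_th}\epsilon\,\zeta\Big]
\end{equation}
for all $\zeta\in H^1$ with compact support in $\xi$.

The $\xi$-derivatives of $\epsilon^{-1}\partial_tf$ and $\epsilon^{-1}\partial_th$ of order $j\in\{1,2,3,4\}$ are $O(N)$ in $L^2(B_c)$. For $j=1$ this follows from their $C^1$ bounds. For $j\ge2$ it follows from the $H^4$ bounds, because rescaling produces the factor $\epsilon^{j-1-(d-1)/2}\le C$.

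Apply $\partial_\xi^\kappa$ to \eqref{weak}, with $1\le|\kappa|\le4$, and test with $\vartheta(\xi)^2\partial_\xi^\kappa\varphi$ for a cutoff $\vartheta$. This bounds $\vartheta\,\partial_\xi^\kappa\nabla\varphi$ in $L^2$ by $CN\sqrt\epsilon$ plus the $L^2$ norms, on the support of $\vartheta$, of lower order $\xi$-derivatives of $\nabla\varphi$. Induction with nested cutoffs gives
\[
\|\partial^\kappa_\xi\nabla\varphi\|_{L^2(B_{c/2}\times(0,\epsilon))}\le CN\sqrt\epsilon\qquad\text{for }|\kappa|\le4.
\]
The equation expresses $\partial_y^2\varphi$ through the other derivatives, so $\|\nabla\varphi\|_{H^4}\le CN\sqrt\epsilon$ on this slab. Stretching $y$ by $\epsilon^{-1}$ shows that $\|F\|_{L^\infty}\le C\epsilon^{-1/2}\|F\|_{H^2}$ for any $F$ on the slab. Thus $\|\nabla\varphi\|_{C^2}\le CN$, and scaling back finishes the proof.
\end{proof}

\section{A bound on the velocity}\label{S.vel}

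Let $a:=\partial_tu+u\cdot\nabla u=-\rho^{-1}\nabla P$ be the acceleration. The main result of this section is the following proposition.

\begin{proposition}\label{P.vel}
The quantities $N$, $\|a\|_{L^2}$, and $\|V\|_{H^s}$ for any $s<\frac{17}4$ stay bounded as $t\nearrow T$.
\end{proposition}

\subsection{The acceleration and the normal velocity}

\begin{lemma}\label{L.acc}
For $t$ near $T$ we have $\|a\|_{L^2}\le CN^2$. Moreover, $\|\chi\,\partial_t^2f\|_{H^{-1/2}}\le C(\chi)N^2$ for each sheet $f$ and each $\chi\in C_c^\infty(B_{r/2})$.
\end{lemma}

\begin{proof}
In each fluid $\dv a=|\nabla u|^2$. By \eqref{outer} and Lemma \ref{L.layer}, the integral of $|\nabla u|^2$ over any vertical segment in $\frac12\C$ is at most $CN^2$. Applying $\partial_t+v\cdot\nabla$ to the first identity in \eqref{kin} gives, on either side of a sheet,
\begin{equation}\label{ftt}
a\cdot(-\nabla f,1)=\partial_t^2f+2v\cdot\nabla\partial_tf+v\cdot(\nabla^2f)v=\partial_t^2f+O(N^2).
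\end{equation}
So the normal component of $a$ jumps by $O(N^2)$ across each sheet.

Let $\zeta\in H^1(\R^d)$ be supported in $\frac12\C$. Then $\int\sup_z|\zeta|\,dx\le C\|\zeta\|_{H^1}$. Integrating by parts in each layer and outer region, we obtain
\begin{equation}\label{local}
\Big|\int_\C a\cdot\nabla\zeta\Big|+\Big|\int_{\C\cap\{z<f\}}a\cdot\nabla\zeta-\int\partial_t^2f\;\zeta(x,f)\,dx\Big|\le CN^2\|\zeta\|_{H^1}
\end{equation}
for every sheet $f$. Every function in $H^{1/2}$ with support in $\operatorname{supp}\chi$ is the trace $\zeta(x,f)$ of such a $\zeta$, with control of the norm. So the second claim follows from the first.

Take a smooth partition of unity $1=\chi_0+\sum_\C\chi_\C$ on $\R^d$, with $\chi_\C$ supported in $\frac12\C$ and $\chi_0=0$ near $Z_T(M)$. Let $q_j(x)=\pm\sigma H$ be the upward jump of $P$ across the sheet $f_j$ of a box, and let
\[
Q:=\sum_\C\chi_\C\sum_jq_j(x)\mathbf 1_{\{z>f_j\}}.
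\]
The piecewise gradient of $Q$ is bounded in $L^2$, and $\tilde P:=P-Q$ does not jump across $\Gamma_t$. We normalize $\tilde P$ to have mean zero on a fixed ball containing all the boxes. Poincar\'e's inequality then gives
\[
\|\nabla(\chi_0\tilde P)\|_{L^2}+\sum_\C\|\chi_\C\tilde P\|_{H^1}\le C(1+\|a\|_{L^2}).
\]

At all times, $u$ is orthogonal to all gradients in $L^2(\R^d)$. Since $\chi_0$ vanishes near the interface, it follows that $\partial_tu$ is orthogonal to $\nabla(\chi_0\tilde P)$. Also, $u\cdot\nabla u$ is bounded in $L^2(\operatorname{supp}\chi_0)$ by interior estimates for harmonic functions. Using \eqref{local} with $\zeta=\chi_\C\tilde P$, we conclude that
\[
\int\rho|a|^2=-\int a\cdot\nabla Q-\int a\cdot\nabla(\chi_0\tilde P)-\sum_\C\int a\cdot\nabla(\chi_\C\tilde P)\le CN^2(1+\|a\|_{L^2}).
\]
This proves the first claim.
\end{proof}

Next we interpolate in time, as in the Landau--Kolmogorov inequality.

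\begin{lemma}\label{L.V}
For $t$ near $T$ and $s<\frac{17}4$ we have $\|V\|_{H^s}\le C(s)N$. Moreover, $\|V\|_{H^4}\le CN^{\gamma}$ for some $\gamma<1$.
\end{lemma}

\begin{proof}
It suffices to prove these bounds for $\partial_tF$, where $F:=\chi f$, $f$ is a sheet, and $\chi\in C_c^\infty(B_{r/2})$ equals $1$ on $B_{r/4}$. Fix $t$ and let $N=N(t)$. With $c$ small enough that Lemma \ref{L.acc} applies on $[t-c,t]$, let
\[
\tau_i:=\frac{c}{2^iN}\qquad\text{and}\qquad D_i:=\frac{F(t)-F(t-\tau_i)}{\tau_i}\qquad(i\ge0).
\]
Then $\|D_i\|_{H^9}\le C2^iN$ and $\|D_i-\partial_tF(t)\|_{H^{-1/2}}\le C2^{-i}N$. If $s=9\theta-\frac12(1-\theta)$ with $\theta\in(0,\frac12)$, interpolation yields
\[
\|D_{i+1}-D_i\|_{H^s}\le C2^{(2\theta-1)i}N.
\]
Summing over $i$ proves the first claim. The argument in \eqref{flux} gives $\|\partial_tF\|_{H^{-1}}\le C$. Interpolating this with the first claim for some $s>4$ proves the second.
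\end{proof}

\subsection{Proof of Proposition \ref{P.vel}}

By Lemmas \ref{L.acc} and \ref{L.V}, it remains to bound $N$. Assume that $N(t)\to\infty$, and let $O(\cdot)$ and $o(\cdot)$ refer to the limit $t\nearrow T$. Lemmas \ref{L.param} and \ref{L.V} give
\begin{equation}\label{small}
\|V\|_{H^4}+\|\partial_tZ\|_{C^1}=o(N).
\end{equation}
We will show that also $\|u\|_{L^\infty}=o(N)$, which contradicts the definition of $N$.

Call a function of space and time {\it negligible} if it has the form $\partial_tb+e$, where the spatial norms of $b$ and $e$ satisfy
\begin{equation}\label{negl}
\|b\|_{C^1}=o(N),\quad\|b\|_{C^2}=O(N),\qquad\|e\|_{C^0}=o(N^2),\quad\|e\|_{C^1}=O(N^2).
\end{equation}

\noindent{\bf Step 1: The pressure in a box.}
We claim that on $B_{r/2}$, each trace of $P$ on each sheet is negligible up to a function of $t$. For the trace from below on $f_1$, this follows from \eqref{bern}, \eqref{outer}, and \eqref{small}, after normalizing $\phi_{f_1}(0,t)=0$. Crossing a sheet changes $P$ by $\pm\sigma H$, which is negligible. It remains to cross a layer $f<z<g$.

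Mark the traces on its top and bottom by $\uparrow$ and $\downarrow$. Let $E:=u^\uparrow-u^\downarrow$ and $\ell:=\phi_g-\phi_f=\int_f^gw\,dz$. By \eqref{kin} and \eqref{bern},
\begin{align*}
P^\uparrow-P^\downarrow&=-\rho\,(\partial_t\ell+\B^\uparrow-\B^\downarrow),\\
\nabla\ell&=(v^\uparrow-v^\downarrow)+(w^\uparrow-w^\downarrow)\nabla g+w^\downarrow\nabla h,\\
\partial_th&=E\cdot(-\nabla g,1)-v^\downarrow\cdot\nabla h,\\
\B^\uparrow-\B^\downarrow&=\tfrac12E\cdot(u^\uparrow+u^\downarrow)-(w^\uparrow-w^\downarrow)\partial_tg-w^\downarrow\partial_th.
\end{align*}
Lemmas \ref{L.gl} and \ref{L.layer} give
\[
|\nabla u^\uparrow|+|\nabla u^\downarrow|\le\frac{CN}{\sqrt h},\qquad|E|+|\partial_th|\le CN\sqrt h,
\]
as well as
\[
|\nabla E|\le Ch\max_z|\nabla^2u|+C|\nabla h|\max_z|\nabla u|\le CN,
\]
where the maxima are over $f\le z\le g$. It follows that $\|\ell\|_{C^2}\le CN$ and $\|\B^\uparrow-\B^\downarrow\|_{C^1}\le CN^2$. With $\Lambda(x):=\min\{N\sqrt h,\max_z|u|\}$, we also have
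\[
|\ell|+|\nabla\ell|\le C\Lambda\qquad\text{and}\qquad|\B^\uparrow-\B^\downarrow|\le CN\Lambda.
\]

Suppose that $\Lambda(x)\ge\lambda N$ for some $x\in B_{r/2}$ and $\lambda>0$. Then $h(x)\ge\lambda^2$, and Lemma \ref{L.layer} shows that $|u|\ge\lambda N/2$ on a set of measure at least $c(\lambda)$. For large $N$ this contradicts the bound on $\|u\|_{L^2}$. Hence $\sup\Lambda=o(N)$, and $P^\uparrow-P^\downarrow$ is negligible.

\smallskip
\noindent{\bf Step 2: The pressure on the whole interface.}
Fix one of the two fluids, and let $u,P,\rho$ refer to it. The components $O$ of the sets $Z_T^{-1}(\frac14\C)$ form a finite open cover of $M$. For $t$ near $T$, the set $Z(O,t)$ lies in a single sheet over $B_{r/2}$. Let $x(p,t)$ be the horizontal component of $Z(p,t)$. Then
\[
(\partial_tb)\circ x=\partial_t(b\circ x)-\partial_tx\cdot(\nabla b)\circ x.
\]
If $b$ is as in \eqref{negl}, the last term satisfies the bounds required of $e$, due to \eqref{small}. So Step 1 shows that $P\circ Z-c_O(t)$ is negligible on $O$ for some function $c_O$.

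If $O$ and $O'$ intersect, evaluation at a common point shows that $c_O-c_{O'}$ is negligible. Since $M$ is connected, we can replace all the $c_O$ by one function. A partition of unity and \eqref{small} now give
\begin{equation}\label{press}
\rho^{-1}P\circ Z-\tfrac12|\partial_tZ|^2=\partial_tb+e+c(t)\qquad\text{on }M\times[t_1,T),
\end{equation}
with $b$ and $e$ satisfying \eqref{negl}.

\smallskip
\noindent{\bf Step 3: A Hamilton--Jacobi equation.}
Let $|\cdot|_t$ be the metric induced on $M$ by $Z(\cdot,t)$. It is bounded in $C^1$ and uniformly equivalent to the fixed metric $|\cdot|$ of $M$. Define the one-forms $\mu:=(u\circ Z)\cdot dZ$ and $\nu:=\partial_tZ\cdot dZ$. The vector $u\circ Z-\partial_tZ$ is tangent to $\Gamma_t$, so its length is $|\mu-\nu|_t$. Locally $\mu=d(\phi\circ Z)$, and Bernoulli's law and \eqref{press} yield
\[
\partial_t(\mu+db)+d\big(\tfrac12|\mu-\nu|_t^2+e\big)=0.
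\]
Let
\[
\Phi(t):=-\int_{t_1}^t\big(\tfrac12|\mu-\nu|_s^2+e\big)ds\qquad\text{and}\qquad\alpha:=(\mu+db)(t_1)-db-\nu.
\]
Then $\mu-\nu=d\Phi+\alpha$, and so
\begin{equation}\label{HJ}
\partial_t\Phi+\tfrac12|d\Phi+\alpha|_t^2+e=0.
\end{equation}
Here $\|\alpha\|_{C^0}=o(N)$ and $\|\alpha\|_{C^1}+\|d\Phi\|_{C^0}=O(N)$.

Fix a small $\epsilon>0$; the constants below do not depend on it. Take $t$ near $T$, and let $N=N(t)$ and $\tau:=(\epsilon N)^{-1}$. Since $N(\cdot)$ increases to infinity, we may assume that $t-\tau\ge t_1$, and that $|\alpha|_s\le\epsilon N$ and $|e|\le\epsilon^2N^2$ at all times $s\in[t-\tau,t]$.

At a minimum point of $\Phi(\cdot,s)$, \eqref{HJ} gives $|\partial_t\Phi|\le2\epsilon^2N^2$. So $\min_M\Phi$ changes by at most $2\epsilon N$ on $[t-\tau,t]$. Given $p\in M$, join a minimum point at time $t-\tau$ to $p$ at time $t$ by a path $\gamma$ with speed at most $C/\tau=C\epsilon N$. Along this path, \eqref{HJ} gives
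\[
\frac d{ds}\Phi(\gamma(s),s)\le\tfrac12|\dot\gamma|_s^2-\alpha(\dot\gamma)-e\le C\epsilon^2N^2.
\]
Therefore
\begin{equation}\label{osc}
\Phi(p,t)\le\min_{M\times[t-\tau,t]}\Phi+C\epsilon N.
\end{equation}

Now let $\lambda:=|d\Phi(p,t)|\le CN$, and let $\gamma$ instead be the characteristic with $\gamma(t)=p$, so that $\dot\gamma$ is dual to $d\Phi+\alpha$ in the metric $|\cdot|_s$. Differentiating \eqref{HJ} in space and using the $C^1$ bounds on $\alpha$, $e$, and the metric, we see that $|d\Phi|$ changes along $\gamma$ at a rate at most $CN^2$. Hence $|d\Phi|\ge\lambda/2$ on $\gamma$ for a time $\tau':=c\lambda N^{-2}\le\tau$ before $t$. On that time interval,
\[
\frac d{ds}\Phi(\gamma(s),s)=\tfrac12|d\Phi|_s^2-\tfrac12|\alpha|_s^2-e\ge c\lambda^2-2\epsilon^2N^2.
\]
Integrating this and comparing with \eqref{osc}, we get $\lambda^3N^{-2}\le C\epsilon N$. That is, $\lambda\le C\epsilon^{1/3}N$.

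Since $p$ and $\epsilon$ were arbitrary, $\|d\Phi\|_{C^0}=o(N)$. This and \eqref{small} show that $u=o(N)$ on $\Gamma_t$, for each of the two fluids. The components of $u^\pm$ are harmonic and $u^-$ vanishes at infinity, so the maximum principle gives $\|u\|_{L^\infty}=o(N)$. This is the desired contradiction.\qed

\section{Absence of contact and proof of Theorem \ref{T.crit}}\label{S.crit}

\begin{proposition}\label{P.emb}
The immersion $Z_T$ is an embedding.
\end{proposition}

The first step of the proof uses a Burgers-type equation on the interface, as do \cite{FIL,CS2} in the plane. The second uses the integral of $1/h$, a functional familiar from thin film equations \cite{BF} and from fluid--beam interaction \cite{GH}.

\begin{proof}
Assume the contrary. Then we may assume that one of our boxes has $J\ge2$. Consider its lowest layer $\mathcal L$, with $f=f_1$, $g=f_2$, and $h=g-f$. By Proposition \ref{P.vel}, $|u|\le K$ for some $K$. Let $R(t):=\frac r2-K(t-t_2)$, with $t_2\ge t_1$ so close to $T$ that $R\ge\frac r4$ on $[t_2,T)$.

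\smallskip
\noindent{\bf Step 1: An upper bound on the expansion of the layer.}
Let $v,m,\B,P,\rho$ denote the traces on the sheet $f$ from above, and mark those from below by a tilde. We claim that
\begin{equation}\label{div}
\dv v\le C\qquad\text{for }t\in[t_2,T)\text{ and }|x|<R(t).
\end{equation}

Below $f$ lies an outer region. So \eqref{outer} and Proposition \ref{P.vel} show that $\tilde m$, $\tilde\B$, and $\partial_tf$ are bounded in $C^2(B_{r/2})$. The same holds for $P-\tilde P=\pm\sigma H$. With $G:=I+\nabla f\otimes\nabla f$, we have $m=Gv+\partial_tf\,\nabla f$ and $\B=\frac12v\cdot Gv-\frac12(\partial_tf)^2$. Subtracting the two versions of \eqref{bern}, we find that the gradient field $\pi:=m-(\tilde\rho/\rho)\tilde m$ satisfies
\[
\partial_t\pi+\nabla\big[\tfrac12(\pi+\beta)\cdot G^{-1}(\pi+\beta)+q\big]=0\qquad\text{and}\qquad v=G^{-1}(\pi+\beta),
\]
where
\[
\beta:=\frac{\tilde\rho}\rho\tilde m-\partial_tf\,\nabla f\qquad\text{and}\qquad q:=\frac{P-\tilde P-\tilde\rho\tilde\B}\rho-\frac12(\partial_tf)^2
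\]
are bounded in $C^2$. Since $\pi$ is bounded, the symmetric matrix $S:=\nabla\pi$ satisfies
\[
(\partial_t+v\cdot\nabla)S=-SG^{-1}S+O(1+|S|).
\]
As $(\partial_t+v\cdot\nabla)G$ is bounded and $\tr(G^{-1}SG^{-1}S)\ge c|S|^2$, it follows that
\[
(\partial_t+v\cdot\nabla)\tr(G^{-1}S)\le-c|S|^2+C(1+|S|)\le C.
\]
A trajectory of $v$ which is in $B_{R(t)}$ at time $t$ lies in $B_{r/2}$ on $[t_2,t]$. Integrating along it and using $\dv v=\tr(G^{-1}S)+O(1)$ proves \eqref{div}.

\smallskip
\noindent{\bf Step 2: A lower bound on the thickness.}
Let $\zeta:=(R(t)^2-|x|^2)_+$ and $\chi:=\zeta^4$, so that $\partial_t\chi+v\cdot\nabla\chi\le0$. Define
\[
\mathcal I(t):=\int\frac\chi h\,dx\qquad\text{and}\qquad\varphi:=\frac\chi{h^2}.
\]
Write $\hat u(x,y)=(\hat v,\hat w)(x,y):=u(x,f(x)+y)$ for $0<y<h$. Conservation of volume gives $\partial_th+\dv\int_0^h\hat v\,dy=0$. Hence
\begin{equation}\label{mass}
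\int\varphi\,\partial_th\,dx=\int h\,v\cdot\nabla\varphi\,dx+\int\!\!\int_0^h(h-y)\,\partial_y\hat v\cdot\nabla\varphi\,dy\,dx.
\end{equation}
The equations $\curl u=0$ and $\dv u=0$ imply
\[
\partial_y\hat v+\nabla f\,\partial_y\hat w=\nabla_x\hat w\qquad\text{and}\qquad\partial_y\hat w-\nabla f\cdot\partial_y\hat v=-\dv_x\hat v.
\]
The matrix acting on $\partial_y\hat u$ here is the identity plus a skew-symmetric matrix, so it is invertible. Thus $\partial_y\hat v=\sum_iL_i(x,t)\,\partial_{x_i}\hat u$, with matrices $L_i$ bounded in $C^1$.

Insert this into the last term of \eqref{mass} and integrate by parts in $x$. There are no boundary terms because $h-y$ vanishes on the top of the layer. Since $|\hat u|\le K$, Lemma \ref{L.gl} bounds that term in absolute value by
\[
C\int h\big((|\nabla h|+h)|\nabla\varphi|+h|\nabla^2\varphi|\big)dx\le C\int\Big(\frac{\zeta^4}h+\frac{\zeta^3}{\sqrt h}+\zeta^2\Big)dx\le C(\mathcal I+1).
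\]
Another integration by parts gives
\[
-\int h\,v\cdot\nabla\varphi\,dx=\int\frac{v\cdot\nabla\chi+2\chi\dv v}h\,dx.
\]
Together with \eqref{div}, this yields
\[
\mathcal I'=\int\frac{\partial_t\chi}h\,dx-\int\varphi\,\partial_th\,dx\le C(\mathcal I+1).
\]
So $\int_{B_{r/8}}h^{-1}dx$ is bounded on $[t_2,T)$.

On the other hand, Lemma \ref{L.gl} gives $h(x,t)\le C(h(0,t)+|x|^2)$, and $h(0,t)\to0$ by Lemma \ref{L.box}. Since $|x|^{-2}$ is not integrable near the origin in dimensions one and two, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.crit}]
If \eqref{loss} fails, then \eqref{hyp} holds after a shift of the initial time. By Lemma \ref{L.param} and Proposition \ref{P.emb}, $\Gamma_t$ converges in $C^7$ to an embedded hypersurface $\Gamma_T$. Elliptic estimates on $\Omega_t^\pm$ are therefore uniform in $t$. For a fixed $s\in(4,\frac{17}4)$, Proposition \ref{P.vel} gives
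\[
\|u^\pm\|_{H^{s+1/2}}\le C(\|u\|_{L^2}+\|V\|_{H^s})\le C.
\]
Then $\partial_tu^\pm=a-u^\pm\cdot\nabla u^\pm$ is bounded in $L^2$, and $\partial_tZ$ is bounded as well. After pulling $u^\pm$ back to the fixed domains bounded by $\Gamma_T$, we find that they converge as $t\nearrow T$ in $L^2$, and by interpolation in $H^{9/2}$. The limits are admissible data at time $T$. Local well-posedness now extends the solution past $T$, contrary to the maximality of $T$.
\end{proof}

\section{Proof of Theorem \ref{T.blow}}\label{S.blow}

By Theorem \ref{T.crit}, it suffices to find smooth data with $T<\infty$. We follow Coutand's idea \cite{Cou} of combining a momentum balance with Bernoulli's law on a wall to obtain a Riccati inequality. Here a plane of symmetry takes the place of the wall. The role of gravity is played by a thin layer, which can carry a large velocity with little energy. In this section, constants are independent of the small parameter $\delta$.

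\subsection{The initial data}

Let $\eta\ge0$ be smooth on $[0,11)$, zero on $[0,1]$, positive on $(1,11)$, and equal to $\sqrt{16-(s-7)^2}$ for $s\in[4,11)$. Let $\vartheta\ge0$ be smooth, equal to $1$ on $[0,2]$, and zero on $[3,\infty)$. Define
\[
\Omega_0^+:=\big\{(x,z):\ |x|<11,\ |z|<\eta(|x|)+\delta\vartheta(|x|)\big\}.
\]
This is a smooth domain diffeomorphic to a ball. We also let
\[
\Pi:=\{z=0\},\qquad\Pi_7:=\Pi\cap\{|x|\le7\},\qquad\T_s:=\big\{(|x|-7)^2+z^2<s^2\big\},
\]
so that $\Pi_7\cup\T_3\subseteq\Omega_0^+$. Fix a smooth vector field $A$ on $\R^{d-1}$ with $A(x)=x$ for $|x|\le7$ and $A(x)=0$ for $|x|\ge\frac{15}2$.

Take a radial $\beta\in C_c^\infty(B_1)$ with $\int\beta=1$. Let $\phi^+$ be the harmonic function on $\Omega_0^+$ with boundary values $-\beta(x)$. Let $\phi^-$ be harmonic on $\Omega_0^-$, with $\nabla\phi^-\in L^2$ and $\partial_n\phi^-=\partial_n\phi^+$. Our initial velocity is
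\[
u_0^\pm:=\delta^{-1/4}\nabla\phi^\pm.
\]
These data are $C^\infty$. They are symmetric under $z\mapsto-z$ and under orthogonal transformations of $x$, and so is the solution. In particular, $w=0$ on $\Pi$, and the flow of each fluid preserves $\Pi$ and $\{z>0\}$.

\begin{lemma}\label{L.data}
For small $\delta$ we have $\|u_0\|_{L^2}^2\le C\delta^{1/2}$ and $\int_\Pi v_0\cdot A\,dx\ge\frac12\delta^{-1/4}$.
\end{lemma}

\begin{proof}
The drop has thickness $2\delta$ over $B_1$. Dirichlet's principle gives
\[
\|\nabla\phi^+\|_{L^2}^2\le\int_{\Omega_0^+}|\nabla\beta|^2\le C\delta.
\]
The domains $\Omega_0^-\cap\{z>0\}$ are Lipschitz uniformly in $\delta$, being the images of a fixed Lipschitz domain under $(x,z)\mapsto(x,z+\delta\vartheta(|x|))$. Extend $\phi^-$ from this domain to $\{z>0\}$, and then evenly in $z$. Since $\phi^-$ is even, we obtain an extension $\psi$ of $\phi^-$ with $\|\nabla\psi\|_{L^2}\le C\|\nabla\phi^-\|_{L^2}$. Then
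\[
\|\nabla\phi^-\|_{L^2}^2=-\int_{\Gamma_0}\phi^-\partial_n\phi^+=-\int_{\Omega_0^+}\nabla\psi\cdot\nabla\phi^+\le C\sqrt\delta\,\|\nabla\phi^-\|_{L^2},
\]
which proves the first claim.

The function $\phi^++\beta$ lies in $H^1_0(\Omega_0^+)$, and its extension by zero is $O(\sqrt\delta)$ in $H^1(\R^d)$. By the trace theorem,
\[
\int_\Pi\nabla_x\phi^+\cdot A\,dx=-\int_\Pi\phi^+\dv A\,dx=\int\beta\dv A\,dx+O(\sqrt\delta)=d-1+O(\sqrt\delta).
\]
This proves the second claim.
\end{proof}

By \eqref{energy}, we now have for all $t<T$
\begin{equation}\label{en2}
\|u\|_{L^2}\le C\qquad\text{and}\qquad|\Gamma_t|\le|\Gamma_0|+C\delta^{1/2}\le C.
\end{equation}

\subsection{A region that the interface does not reach}

\begin{lemma}\label{L.safe}
There is $\tau_0>0$ such that for all small $\delta$ and all $t<\min\{T,\tau_0\}$ we have $\Pi_7\cup\overline{\T_1}\subseteq\Omega_t^+$.
\end{lemma}

\begin{proof}
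Let $\Gamma_t^\uparrow:=\Gamma_t\cap\{z>0\}$, and let $\Sigma$ be the graph of $\eta(|x|)$ over $B_{11}$. Extend the upward unit normal of $\Sigma$ and cut it off in a small neighborhood of a large compact part of $\Sigma$. This gives a field $\xi\in C_c^\infty(\R^d)$, independent of $\delta$, which satisfies $|\xi|\le1$, vanishes on $\T_2$ and on $\Pi\setminus\Pi_7$, and has
\begin{equation}\label{cal}
\int_{\Gamma_0^\uparrow}\xi\cdot n\ge|\Gamma_0^\uparrow|-\frac18
\end{equation}
for all small $\delta$.

Suppose that $t_*<T$ is the first time at which $\Gamma_t$ meets $\Pi_7\cup\overline{\T_1}$. For $t<t_*$, the divergence theorem gives
\[
\int_{\Gamma_t^\uparrow}\xi\cdot n=\int_{\Omega_t^+\cap\{z>0\}}\dv\xi+\int_{\Pi_7}\xi_d.
\]
The time derivative of the right-hand side is $\int_{\Omega_t^+\cap\{z>0\}}u\cdot\nabla\dv\xi=O(1)$. From \eqref{en2} and \eqref{cal} we obtain
\begin{equation}\label{cost}
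|\Gamma_{t_*}^\uparrow\cap\T_2|\le|\Gamma_{t_*}^\uparrow|-\int_{\Gamma_{t_*}^\uparrow}\xi\cdot n\le\frac18+C\delta^{1/2}+Ct_*.
\end{equation}

No point of $\Gamma_{t_*}\cap\Pi$ has $|x|<7$. Indeed, its backward trajectory under $u^+$ stays in $\Gamma_t\cap\Pi$ and would meet $\Pi_7$ at an earlier time. Hence $\Gamma_{t_*}$ meets $\overline{\T_1}$. It also meets the axis $\{x=0\}$, because the origin is in $\Omega_{t_*}^+$. Being connected, it meets $\partial\T_s$ for each $s\in(1,2)$. When $d=3$, by rotational symmetry each such intersection contains a circle of radius at least $5$. In both dimensions, the coarea formula gives $|\Gamma_{t_*}\cap\T_2|\ge1$. So the left-hand side of \eqref{cost} is at least $\frac12$, and $t_*\ge c$ for all small $\delta$.
\end{proof}

\subsection{The Riccati inequality}

\begin{proof}[Proof of Theorem \ref{T.blow}]
Consider times $t<\min\{T,\tau_0\}$. By Lemma \ref{L.safe}, the set $\Pi\cap\{|x|\le8\}$ lies in $\Omega_t^+$. On this set \eqref{euler} gives $\partial_tv+\nabla_x(\frac12|v|^2+P/\rho^+)=0$. Hence
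\begin{equation}\label{axis}
\frac d{dt}\int_\Pi v\cdot A\,dx=\int_\Pi\Big(\frac12|v|^2+\frac P{\rho^+}\Big)\dv A\,dx.
\end{equation}

We eliminate the pressure using the momentum in the upper half-space. Take $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$, and let
\[
Y(x,z):=\big(-\chi'(z)A(x),\ \chi(z)\dv A(x)\big).
\]
This field is divergence free and vanishes on $\Gamma_t\cap\Pi$, so $\int_{\Gamma_t^\uparrow}H\,Y\cdot n=\int_{\Gamma_t^\uparrow}\dv_\Gamma Y$. Testing \eqref{euler} with $Y$ on $\Omega_t^\pm\cap\{z>0\}$ and using \eqref{bc} gives
\begin{equation}\label{mom}
\frac d{dt}\int_{\{z>0\}}\rho\,u\cdot Y=\int_{\{z>0\}}\rho\,u\otimes u:\nabla Y-\sigma\int_{\Gamma_t^\uparrow}\dv_\Gamma Y+\int_\Pi P\dv A\,dx.
\end{equation}
The first two terms on the right are $O(1)$ by \eqref{en2}. Define
\[
X(t):=\int_\Pi v\cdot A\,dx-\frac1{\rho^+}\int_{\{z>0\}}\rho\,u\cdot Y.
\]
Then \eqref{axis} and \eqref{mom} yield
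\[
X'=\frac12\int_\Pi|v|^2\dv A\,dx+O(1).
\]

On $\Pi_7$ we have $\dv A=d-1\ge1$. Every other point of $\Pi$ in the support of $A$ is the center of a ball of radius $\frac12$ contained in $\T_1$. Since $u$ is harmonic on that ball, \eqref{en2} gives $|v|\le C$ at such points. It follows that
\[
X'\ge\frac12\|v\|_{L^2(\Pi_7)}^2-C\qquad\text{and}\qquad|X|\le C\|v\|_{L^2(\Pi_7)}+C,
\]
and so $X'\ge cX^2-C$.

Lemma \ref{L.data} shows that $X(0)\ge\frac14\delta^{-1/4}$ for small $\delta$. Thus $X$ increases and $X'\ge\frac c2X^2$, so $X$ cannot remain finite beyond time $8c^{-1}\delta^{1/4}$. If $\delta$ is so small that this time is less than $\tau_0$, then $T\le8c^{-1}\delta^{1/4}$. Theorem \ref{T.crit} now gives \eqref{loss}.
\end{proof}

{\it Remark.} Apart from symmetry, the proof uses only inequalities on the data that persist under small perturbations. So \eqref{loss} also holds, with a finite $T$, for all nearby data with the same symmetries.

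\end{document}
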